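\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\A{\mathbb A}\def\F{\mathbb F}\def\P{\mathbb P}
\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\Gm{\mathbb G_{\mathrm m}}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}
\def\cF{\mathcal F}\def\cK{\mathcal K}\def\cN{\mathcal N}
\def\cO{\mathcal O}\def\cS{\mathcal S}\def\cZ{\mathcal Z}
\def\sP{\mathscr P}\def\vh{\mathbf h}\def\eps{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\vol}{vol}

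\begin{document}

\title[Rational points on blow-ups and parabolic bundles]
{Manin's conjecture for the blow-up of $\P^n$ in $n+3$ points and for
moduli spaces of parabolic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant, for the blow-up of
$\P^n$ in $n+3$ rational points in linearly general position. The result
holds in every dimension and for every anticanonical height, and the
exceptional set is an explicit union of $2^{n+2}$ divisors. For $n\ge5$
this is the largest number of general points whose blow-up is log Fano.

More generally, we obtain the asymptotic formula, together with
equidistribution, for all smooth projective moduli spaces of stable rank
two parabolic bundles on $\P^1_\Q$ which have rational marked points and
maximal Picard rank. These include Fano varieties of every even dimension.
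\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Set-up and motivation}
Let $X$ be a smooth projective variety over $\Q$ with big anticanonical
class, and let $H$ be the height defined by an adelic metric on $-K_X$. For
an open subset $X^\circ\subseteq X$ we put
\[
N(X^\circ;B)=\#\{P\in X^\circ(\Q):~H(P)\le B\}.
\]
The varieties in this paper are rational, and the Galois action on their
geometric Picard groups is trivial. For Fano varieties of this kind, and
for their close relatives, the conjecture of Manin~\cite{BM,FMT} as refined
by Peyre~\cite{Pey} predicts that
\begin{equation}\label{eq:Manin}
N(X^\circ;B)=(\alpha(X)\,\tau(X(\A))+o(1))\,B(\log B)^{\rho-1}
\end{equation}
for a suitable $X^\circ$, possibly after a further thin set has been
removed. Here $\rho$ is the rank of $\Pic X$, $\tau$ is the Tamagawa
measure attached to the metric, and
\[
\alpha(X)=\frac1{(\rho-1)!}\int_{\Eff(X)^\vee}e^{-\kappa(\beta)}\,d\beta,
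\qquad \kappa(\beta)=\langle\beta,-K_X\rangle .
\]
The integral is over the dual of the effective cone, with $d\beta$
normalised by the lattice $(\Pic X)^\vee$.

In high dimension, most of the known cases of~\eqref{eq:Manin} rely either
on a large group of automorphisms, see~\cite{BT,CLT,FMT,Equiv}, or on the
circle method. Here we treat a classical series of varieties which have no
continuous automorphisms, and whose Picard rank grows with the dimension.

\subsection{Blow-ups of projective space}
Consider the blow-up of $\P^n$ in $r$ rational points in linearly general
position. For $r\le n+1$ it is toric, and~\eqref{eq:Manin} is due to Batyrev
and Tschinkel~\cite{BT}. For $r=n+2$ and $n=2$ it is the split quintic del
Pezzo surface, treated by de la Bret\`eche~\cite{dlB1}; see~\cite{BD,HBL}
for recent extensions. For $r=n+2$ and $n=3$ it is a small resolution of the
Segre cubic, whose rational points are counted in~\cite{dlB2}.

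We take $r=n+3$, the first value for which these varieties have moduli. For
$n\ge5$ it is also the last value for which the general blow-up is a Mori
dream space or is log Fano, by results of Mukai~\cite{Muk}, Castravet and
Tevelev~\cite{CT}, and Araujo and Massarenti~\cite{AM}.

When $n=2$ we obtain the split quartic del Pezzo surfaces. For quartic del
Pezzo surfaces with a conic fibration, bounds of the expected order are given
by Browning and Sofos~\cite{BS}, see also~\cite{FLS}. De la Bret\`eche and
Browning~\cite{dlBB} have proved an asymptotic formula for one non-split
example, and Das, Lehmann, Tanimoto and Tosteson~\cite{DLTT} have studied the
split case over function fields. Our argument includes $n=2$, but our
concern is with $n\ge3$. There we know of no earlier asymptotic formula, nor
of an upper bound of the expected order.

\subsection{Parabolic bundles}\label{sec:par}
Throughout, $n\ge2$ and $m=n+3$. We fix $m$ distinct rational points of
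$\P^1$. After a change of coordinate they are integers
\[
\lambda_1=0,\ \lambda_2,\ \ldots,\ \lambda_m .
\]
A {\it parabolic bundle\/} is a vector bundle $N$ on $\P^1$ of rank $2$ and
degree $1$, together with a line $\ell_j$ in each fibre $N_{\lambda_j}$. We
consider families of such objects up to twisting by line bundles from the
base; equivalently, $\ell_1$ is trivialised. They form a smooth algebraic
stack $\sP$ over $\Q$ of dimension $n$.

We call a smooth projective variety $X$ over $\Q$ a {\it full moduli
space\/} if it is given as an open substack of $\sP$ whose complement has
codimension at least $2$. The blow-up of $\P^n$ in $n+3$ points is an
example. This goes back to Bauer~\cite{Bau}, see also~\cite{Muk}, and we
check it directly in Section~\ref{sec:examples}.

A full moduli space carries the line bundles
\[
T_j=\Hom(\ell_j,N_{\lambda_j}/\ell_j),\qquad j=1,\ldots,m.
\]
For $I\subseteq\{1,\ldots,m\}$ we have the {\it elementary transform\/}
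\[
N^I=\ker\Bigl(N\to\bigoplus_{j\in I}N_{\lambda_j}/\ell_j\Bigr).
\]
If $\#I=2k+1$, we let $D_I\subset X$ be the locus where
$N^I\not\cong\cO(-k)^{\oplus2}$. This is a prime divisor, see
Lemma~\ref{lem:elem}. From now on
\begin{equation}\label{eq:Xcirc}
X^\circ=X\setminus\bigcup_{\#I\ \mathrm{odd}}D_I .
\end{equation}

Our approach is as follows. A rational point of $X$ gives a vector bundle on
$\P^1_\Z$, whose fibres at the $\lambda_j$ are planar lattices, together
with a primitive vector in each of these lattices. A disc of area $R$
contains $O(1+R)$ primitive vectors of a unimodular lattice, whatever its
shape. So if all the heights attached to the $T_j$ are large, we need no
information on the joint distribution of the $m$ lattices. The elementary
transformation at $\lambda_j$ inverts $T_j$, and this reduces us to the case
where at most one of these heights is small. That one is handled by
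averaging. Finally, to sum over the bundles themselves, we present them by
pencils of matrices and unfold an adelic integral in the manner of Siegel
and Weil~\cite{Weil}.

For $n=2$, the choice of an elementary transformation corresponds to the
choice between two complementary conic fibrations, a device which appears
in~\cite{dlBB,BS}. We also use Peyre's idea~\cite{Pey2} of prescribing all
heights at once, and a version of the sieve of Ekedahl~\cite{Eke}.

\subsection{Notation and conventions}\label{sec:not}
We write $U\ll V$ or $U=O(V)$ if $|U|\le cV$ for a constant $c$, and
$U\asymp V$ if $U\ll V\ll U$. The constants may depend on the varieties,
metrics, test functions and bounded sets that have been fixed.

The letter $p$ denotes a prime, $v$ a place of $\Q$, and $\A$ the ring of
adeles, with its usual Haar measure. On $\A^\times$ we use the measure
$d^\times a$ which is $da/|a|$ at infinity and gives $\Z_p^\times$ volume
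$1$. We put
\[
\|t\|_p=\max\{1,|t|_p\},\qquad \|t\|_\infty=(1+t^2)^{1/2},
\]
and $\|t\|=\prod_v\|t_v\|_v$ for $t\in\A$. Let
\[
d\mu_1=\frac{dt_\infty}{\|t_\infty\|_\infty^2}
\prod_p\Bigl(1-\frac1p\Bigr)\frac{dt_p}{\|t_p\|_p^2}
\]
be the Tamagawa measure of $\P^1(\A)$, and let $\mu=\mu_1^{\otimes m}$. The
measure $\tau$ is formed in the same way, with convergence factors
$(1-1/p)^\rho$.

An open subset is {\it big\/} if its complement has codimension at least
$2$. Its adelic points are given the restricted product topology. Since
$\sum p^{-2}$ converges, they form a set of full measure in the ambient
adelic space for each of the measures we use.

Adelic metrics are continuous at every place and come from an integral model
at almost all places. Thus the product over $v$ of the ratios of two adelic
metrics is a continuous function of the adelic point. We fix adelic metrics
on a basis of $\Pic X$ which induce the given metric on $-K_X$. This can be
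arranged by changing one of them at finitely many places. The logarithmic
heights then define a map
\[
\vh:X(\Q)\to(\Pic X)^\vee_\R\qquad\text{with}\qquad
\kappa(\vh(P))=\log H(P).
\]

\section{Main results}

\subsection{Counting points on blow-ups}
Let $p_1,\ldots,p_m\in\P^n(\Q)$ be points of which any $n+1$ are linearly
independent. The linear relations among representing vectors form a plane in
$\Q^m$, in which no non-zero vector has two zero coordinates. After
rescaling the representatives, this plane is spanned by $(1,\ldots,1)$ and
by a vector $(\lambda_1,\ldots,\lambda_m)$ as in Section~\ref{sec:par}. So
we may assume that
\begin{equation}\label{eq:Gale}
\P^n=\P\bigl(\Q^m/\langle(1,\ldots,1),(\lambda_1,\ldots,\lambda_m)\rangle\bigr)
\end{equation}
and that $p_j$ is the image of the $j$th coordinate vector. For
$\#I=2k+1\ge3$, the determinant
\[
f_I(t)=\det\bigl(1,\lambda_j,\ldots,\lambda_j^k,\,
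t_j,t_j\lambda_j,\ldots,t_j\lambda_j^{k-1}\bigr)_{j\in I}
\]
is a well-defined form of degree $k$ on the space~\eqref{eq:Gale}.

\begin{thm}\label{thm:blowup}
Let $X$ be the blow-up of $\P^n$ in $p_1,\ldots,p_{n+3}$, and let $X^\circ$
be the open set on which none of the forms $f_I$ vanishes. For every adelic
metric on $-K_X$ we have, as $B\to\infty$,
\[
N(X^\circ;B)=\left(\frac{n+2}{2(n+1)\,(n+3)!}\,\tau(X(\A))+o(1)\right)
B(\log B)^{n+3}.
\]
This agrees with the prediction~\eqref{eq:Manin}.
\end{thm}

For example, if $H_0$ is the usual height on projective space and
$\mathrm{pr}_j$ is the projection from $p_j$, one can take
\[
H(x)=H_0(x)^{n+1}\prod_{j=1}^{n+3}
\left(\frac{H_0(\mathrm{pr}_j(x))}{H_0(x)}\right)^{n-1}.
\]

\begin{rem}
For $n=2$ the set $X^\circ$ is the complement of the $16$ lines, and the
rational factor has the familiar value $1/180$. For $n=3$ the quadrics
through the six points define a map of degree two onto $\P^3$, branched
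along a Kummer surface. So in this case we count points on a quartic double
solid with $16$ nodes.
\end{rem}

\subsection{Counting points on moduli spaces}
Theorem~\ref{thm:blowup} is a special case of the following result.

\begin{thm}\label{thm:moduli}
Let $X$ be a full moduli space, with $X^\circ$ as in~\eqref{eq:Xcirc}. Then
\[
\rho=m+1\qquad\text{and}\qquad\alpha(X)=\frac{m-1}{2(m-2)\,m!}.
\]
For every adelic metric on $-K_X$ and every continuous function $\varphi$ on
$X(\A)$ we have, as $B\to\infty$,
\[
\sum_{\substack{P\in X^\circ(\Q)\\ H(P)\le B}}\varphi(P)
=\left(\alpha(X)\int_{X(\A)}\varphi\,d\tau+o(1)\right)B(\log B)^m .
\]
\end{thm}

Given rational weights $w_j\in(0,1)$, a parabolic bundle is {\it stable\/}
if every line subbundle $F\subset N$ satisfies
\begin{equation}\label{eq:stable}
1-2\deg F+\sum_{\ell_j\ne F_{\lambda_j}}w_j
-\sum_{\ell_j=F_{\lambda_j}}w_j>0 .
\end{equation}
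When the left hand side cannot vanish, the stable bundles form an open
substack of $\sP$ which is a smooth projective variety $X_w$,
see~\cite{BY,MS}. If $X_w$ is non-empty, it is full exactly when its Picard
rank has the maximal value $m+1$, see Section~\ref{sec:examples}.

For $m=2g+1$ and $w=(1/2,\ldots,1/2)$, the variety $X_w$ is Fano of
dimension $2g-2$. By a theorem of Casagrande~\cite{Cas}, see also~\cite{AC},
it is a $\Q$-form of the variety of $(g-2)$-planes on a smooth intersection
of two quadrics in $\P^{2g}$.

\begin{cor}\label{cor:Fano}
For every $g\ge2$, the formula~\eqref{eq:Manin} holds for this Fano variety,
with $\rho=2g+2$.
\end{cor}

\subsection{Counting points with all heights prescribed}
For $J\subseteq\{1,\ldots,m\}$ of even size we put
\[
E_j^J=D_{J\triangle\{j\}},\qquad
T_j^J=\begin{cases}T_j,&j\notin J,\\-T_j,&j\in J,\end{cases}
\]
where $\triangle$ is the symmetric difference. Let
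$\cC_J\subset(\Pic X)^\vee_\R$ be the cone defined by
\[
\langle\beta,E_j^J\rangle\ge0\quad(1\le j\le m),\qquad
\langle\beta,T_j^J\rangle\ge0\quad(2\le j\le m).
\]
We show in Section~\ref{sec:sum} that these $2^{m-1}$ cones tile
$\Eff(X)^\vee$. Theorem~\ref{thm:moduli} is then obtained by summing the
following estimates.

\begin{thm}\label{thm:multi}
Let $X$ be a full moduli space, and let $\cB\subset(\Pic X)^\vee_\R$ be a
bounded set whose boundary has measure zero.
\begin{enumerate}
\item[(i)] Uniformly over $\beta\in(\Pic X)_\R^\vee$ we have
\[
\#\{P\in X^\circ(\Q):~\vh(P)\in\beta+\cB\}\ll e^{\kappa(\beta)} .
\]
\item[(ii)] Let $\beta\to\infty$ in a closed cone whose non-zero points are
interior to some $\cC_J$. Then for every continuous function $\varphi$ on
$X(\A)$,
\[
e^{-\kappa(\beta)}
\sum_{\substack{P\in X^\circ(\Q)\\ \vh(P)\in\beta+\cB}}\varphi(P)
\longrightarrow\int_{X(\A)}\varphi\,d\tau\int_\cB e^{\kappa(s)}\,ds .
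\]
\end{enumerate}
\end{thm}

\section{Analytic number theory background}

\subsection{Fractions close to a real number}
We start with a well-known bound.

\begin{lemma}\label{lem:prim}
A symmetric convex region of area $R$ contains $O(1+R/d)$ pairwise
non-proportional vectors of a planar lattice of covolume $d$.
\end{lemma}

\begin{proof}
If there are at least two such vectors, order them and their negatives by
argument. Neighbouring vectors span triangles with disjoint interiors, each
of area at least $d/2$.
\end{proof}

Let $\eps>0$ and $\xi\in\R$. For $y\in\Q$, let $t_{\eps,\xi}(y)$ be the
adele with real component $(y+\xi)/\eps$ and all other components equal to
$y$. If $y=r/q$ in lowest terms with $q\ge1$, then
\begin{equation}\label{eq:z}
\|t_{\eps,\xi}(y)\|=|z(q,r)|,\qquad\text{where}\quad
z(q,r)=\bigl(q,(r+q\xi)/\eps\bigr)
\end{equation}
and $|\cdot|$ is the Euclidean norm. The vectors $z(q,r)$ with
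$(q,r)\in\Z^2$ form a lattice of covolume $1/\eps$. For fixed $q\ge1$, the
number of $r$ with $|r+q\xi|\le\eps Q$ has mean value $2\eps Q$ over any
unit interval of $\xi$. Hence, over any such interval and for all $Q>0$,
\begin{equation}\label{eq:mean}
\int\#\{(q,r)\in\Z^2:~q\ge1,\ |z(q,r)|\le Q\}\,d\xi\le2\eps Q^2 .
\end{equation}

\begin{lemma}\label{lem:adelic}
For $a\in\A^\times$, $\xi\in\A$ and $R>0$, let $n(a,\xi;R)$ be the number of
$y\in\Q$ with $|a|^{-1}\|a(y+\xi)\|^2\le R$. Then, uniformly,
\[
n(a,\xi;R)\ll1+R\qquad\text{and}\qquad
\int_{\A/\Q}n(a,\xi;R)\,d\xi\le2R .
\]
\end{lemma}

\begin{proof}
The count is unchanged if $(a,\xi)$ is replaced by $(ac,\xi/c)$ with
$c\in\Q^\times$, or if $a$ is multiplied by an element of
$\widehat\Z^\times$. So we may take $a$ equal to $1/\eps$ at infinity and to
$1$ elsewhere. The count then depends only on $\xi$ modulo $\Q+\widehat\Z$,
so we may take $\xi\in[0,1)$. Now use~\eqref{eq:z}, Lemma~\ref{lem:prim}
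and~\eqref{eq:mean}, with $\eps Q^2=R$.
\end{proof}

For $\psi\in C_c(\P^1(\A)\times\R)$ we put
\begin{align*}
S(\xi)&=\frac1{\eps Q^2}\sum_{y\in\Q}
\psi\bigl(t_{\eps,\xi}(y),\log(\|t_{\eps,\xi}(y)\|/Q)\bigr),\\
I(\psi)&=\iint\psi(t,s)e^{2s}\,d\mu_1(t)\,ds .
\end{align*}
For $\psi$ supported in a fixed compact set, \eqref{eq:mean} shows that the
integral of $|S|$ over a unit interval is $O(\sup|\psi|)$. If
$\eps Q^2\ge1$, then Lemma~\ref{lem:prim} gives $S(\xi)\ll\sup|\psi|$ for
every $\xi$.

\begin{lemma}\label{lem:one}
Let $Q\to\infty$, with $\eps$ varying arbitrarily.
\begin{enumerate}
\item[(i)] We have $\int_0^1S(\xi)\,d\xi\to I(\psi)$.
\item[(ii)] If also $\eps Q^2\to\infty$, then $S\to I(\psi)$ in $L^1$ on
every fixed bounded interval.
\end{enumerate}
\end{lemma}

\begin{proof}
By the bounds above and the Stone--Weierstrass theorem, we may assume that
$\psi$ is the product of a function of $(t_\infty,s)$ and the indicator
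function of a class in $\P^1(\Z/d\Z)$. Then
\[
S(\xi)=\frac1{\eps Q^2}\sum\omega(z(q,r)/Q),\qquad
I(\psi)=\frac{1}{2\zeta(2)\,\#\P^1(\Z/d\Z)}\int_{\R^2}\omega .
\]
Here $\omega$ is an even continuous function of compact support, and the sum
is over coprime pairs in the given class with $q\ge1$.

Let $M\ge d$, and relax coprimality to the absence of common prime factors
$p\le M$. By~\eqref{eq:mean}, the error in $L^1$ is
$O(\sum_{p>M}p^{-2})=O(1/M)$. The relaxed conditions define a union of
classes modulo some $d_1$, of density
$\prod_{p\le M}(1-p^{-2})/\#\P^1(\Z/d\Z)$. It therefore suffices to study
the sum $S^*(\xi)$ over a single class modulo $d_1$, still with $q\ge1$, and
to compare it with $I^*=(2d_1^2)^{-1}\int\omega$.

For~(i), fix $q\ll Q$. The sum over $r$ is a function of $q\xi$ with period
$d_1$. Its mean value is $\eps Qd_1^{-1}\int\omega(q/Q,u)\,du$, and the mean
of its absolute value is $O(\eps Q)$. So its integral over $\xi\in[0,1]$
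differs from its mean value by $O(\eps Q/q)$. Summing over $q$, we obtain a
Riemann sum for $I^*$ and an error $O(Q^{-1}\log Q)$.

For~(ii), since $S$ is bounded, it is enough to show that $S^*\to I^*$ in
measure. Now $S^*$ is a Riemann sum over a half-plane. So it is enough to
show that the second minimum of the lattice $\{z(q,r)/Q\}$ tends to zero in
measure. If this minimum exceeds a fixed $\theta>0$, then by Minkowski's
theorem the lattice has a non-zero vector of length
$O(1/(\theta\eps Q^2))$. Non-zero vectors with $q=0$ have length at least
$1/(\eps Q)$, so for large $Q$ this vector has $q\ne0$. By~\eqref{eq:mean},
this happens for a set of $\xi$ of measure $O(1/(\theta^2\eps Q^2))=o(1)$.
\end{proof}

\subsection{A geometric sieve}
Given $\eps,Q_1,\ldots,Q_m>0$, we put
\[
\Delta=\min\{Q_1,\ldots,Q_m,\eps Q_2^2,\ldots,\eps Q_m^2\},\qquad
\Theta=(2+\eps)\max_jQ_j,
\]
and assume that $\Delta\ge2$. We stress that $\eps Q_1^2$ may be small. For
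$y\in\Q^m$ and $\xi,\eta\in[0,1]$ we write
\begin{equation}\label{eq:tj}
t=(t_1,\ldots,t_m),\qquad t_j=t_{\eps,\,\xi+\lambda_j\eta}(y_j).
\end{equation}
For $0\le i\le m$ we define a measure on $\Q^i$ by
\[
\nu_i(\cS)=\prod_{j\le i}\frac1{\eps Q_j^2}\int_0^1\!\!\int_0^1
\#\{y\in\cS:~\|t_j\|\le Q_j\text{ for }j\le i\}\,d\xi\,d\eta ,
\]
so that $\nu_0$ is a unit mass. The next lemma adapts the elimination
argument of Ekedahl~\cite{Eke} to these measures.

\begin{lemma}\label{lem:sieve}
We have $\nu_m(\Q^m)\ll1$. Let $\cZ$ be a closed subscheme of $(\P^1_\Z)^m$
whose generic fibre has codimension at least $2$. If $M$ and $\Delta$ are
large enough, then
\[
\nu_m\bigl(\{y:~y\bmod p\in\cZ(\F_p)\text{ for some }p>M\}\bigr)
\ll\frac1M+\frac{\log\Theta}\Delta .
\]
\end{lemma}

\begin{proof}
We first claim that for $1\le i\le m$, $y'\in\Q^{i-1}$ and
$b\in\P^1(\F_p)$,
\begin{equation}\label{eq:cond}
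\begin{split}
\nu_i(\{y'\}\times\Q)&\ll\nu_{i-1}(\{y'\}),\\
\nu_i(\{(y',y_i):~y_i\equiv b\bmod p\})&\ll
(p^{-1}+\Delta^{-1})\,\nu_{i-1}(\{y'\}).
\end{split}
\end{equation}
The congruence confines $(q,r)$ to a sublattice of index $p$. So for $i\ge2$
both bounds follow from Lemma~\ref{lem:prim}, applied for each $(\xi,\eta)$.
For $i=1$ the first bound is~\eqref{eq:mean}. For the second, consider
$y_1=r/q$ with $R\le q<2R$, and put $u=\eps Q_1/R$. Such a fraction is
counted for a set of $\xi$ of measure $O(\min\{1,u\})$, and only if
$|r|\le2R(1+u)$. By Lemma~\ref{lem:prim}, the contribution to the integral
is
\[
\ll\min\{1,u\}\left(1+\frac{R^2(1+u)}p\right)
\ll\frac{\eps Q_1}R+\frac{\eps Q_1R}p .
\]
Summing over the powers of two $R\le Q_1$ and dividing by $\eps Q_1^2$, we
obtain~\eqref{eq:cond}.

In particular all the $\nu_i$ have bounded mass, and for $p\le2\Delta$ each
class in $\P^1(\F_p)^i$ has $\nu_i$-measure $O(p^{-i})$. As
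$\#\cZ(\F_p)\ll p^{m-2}$, the primes $M<p\le\Delta$ contribute $O(1/M)$.

For the primes $p>\Delta$, we prove the bound $O(\Delta^{-1}\log\Theta)$ for
$\nu_i$ and subschemes $\cZ\subset(\P_\Z^1)^i$ by induction on $i$. For
$i=1$ the generic fibre is empty and there is nothing to prove. Let $i\ge2$.
The projection of $\cZ_\Q$ to the first $i-1$ factors lies in the zero set
of a non-zero multihomogeneous form $f$ with coprime integer coefficients.
Let $\cZ'\subset(\P^1_\Z)^{i-1}$ be the locus over which the fibre of $\cZ$
is all of $\P^1$. Its generic fibre again has codimension at least $2$.

Suppose that $y=(y',y_i)$ reduces into $\cZ$ modulo some $p>\Delta$. Then
$p\mid f(y')$, where $f$ is evaluated at coprime coordinates. There are
three cases.

\textbf{Case 1:} $f(y')=0$. Reducing modulo a prime in $[\Delta,2\Delta]$,
we see that these $y$ have measure $O(1/\Delta)$.

\textbf{Case 2:} $y'$ reduces into $\cZ'$ modulo $p$. Here we use the
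induction hypothesis and the first bound in~\eqref{eq:cond}.

\textbf{Case 3:} Neither of these holds. Then
$0<|f(y')|\le\Theta^{O(1)}$, so each $y'$ leaves $O(\log\Theta)$ choices of
$p$. Each of these leaves $O(1)$ classes for $y_i$ modulo $p$. The second
bound in~\eqref{eq:cond} gives $O(\Delta^{-1}\log\Theta)$.
\end{proof}

\subsection{Joint distribution of several fractions}
Let $Y$ be a big open subset of $(\P^1)^m$, and let
$\Psi\in C_c(Y(\A)\times\R^m)$ be extended by zero to
$\P^1(\A)^m\times\R^m$. With $t$ as in~\eqref{eq:tj}, we put
\[
\Sigma(\Psi)=\prod_{j=1}^m\frac1{\eps Q_j^2}\int_0^1\!\!\int_0^1
\sum_{y\in\Q^m}\Psi\bigl(t,(\log(\|t_j\|/Q_j))_j\bigr)\,d\xi\,d\eta .
\]

\begin{lemma}\label{lem:joint}
For $\Psi$ supported in a fixed compact set we have
$\Sigma(\Psi)\ll\sup|\Psi|$. If $\Delta/\log\Theta\to\infty$, then
\[
\Sigma(\Psi)\longrightarrow
\iint\Psi(t,s)e^{2(s_1+\cdots+s_m)}\,d\mu(t)\,ds .
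\]
\end{lemma}

\begin{proof}
The bound follows from Lemma~\ref{lem:sieve}, with each $Q_j$ enlarged by a
constant factor. So we may approximate $\Psi$ uniformly.

First let $Y=(\P^1)^m$. We may assume that $\Psi=\prod_j\psi_j(t_j,s_j)$.
Since $\lambda_1=0$, we have, in an obvious notation,
\[
\Sigma(\Psi)=\int_0^1S_1(\xi)\int_0^1\prod_{j=2}^m
S_j(\xi+\lambda_j\eta)\,d\eta\,d\xi .
\]
For $j\ge2$ the functions $S_j$ are bounded and $\lambda_j\ne0$. Hence, by
Lemma~\ref{lem:one}(ii), the inner integral tends to
$\prod_{j\ge2}I(\psi_j)$ uniformly in $\xi$. We conclude by
Lemma~\ref{lem:one}(i) and the bound $\int_0^1|S_1|\ll1$.

In general, let $\cZ$ be the closure in $(\P^1_\Z)^m$ of the complement of
$Y$. We may assume that $\Psi$ is a compactly supported continuous function
of $s$ and of finitely many components $t_v$, multiplied by the indicator
function of the condition that $t_p\bmod p\notin\cZ$ for all other $p$. If
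we drop this condition for $p>M$, the case already treated applies. By
Lemma~\ref{lem:sieve} this changes $\Sigma(\Psi)$ by $O(1/M)+o(1)$, and it
changes the integral by $O(1/M)$. Now let $M\to\infty$.
\end{proof}

\section{Preliminaries on parabolic bundles}

In this section $X$ is a full moduli space, with universal bundle $\cN$ on
$X\times\P^1$.

\subsection{The generic splitting type}\label{sec:generic}
Let $N_0=\cO\oplus\cO(1)$. We describe a line in its fibre at $\lambda_j$ by
a spanning vector $(1,t_j)$, with $t_j=\infty$ for the fibre of $\cO(1)$.
The group $\Gamma=\Aut(N_0)/\Gm$ consists of the transformations
\[
\gamma=(a,\xi,\eta):\quad t_j\mapsto a(t_j+\xi+\lambda_j\eta),\qquad a\ne0 .
\]
The open substack of $\sP$ on which $N\cong N_0$ is $[(\P^1)^m/\Gamma]$. It
is big. Indeed, forgetting the lines is a smooth morphism, and for $i\ge2$
the splitting type $N=\cO(1-i)\oplus\cO(i)$ has codimension
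$\dim H^1(\End N)=2i-2$.

Intersecting this substack with $X$, we obtain big open subsets
$X_0\subseteq X$ and $Y\subset(\P^1)^m$, and a $\Gamma$-torsor
\[
\pi:Y\to X_0 .
\]
As $\Gamma$ is split solvable, $\pi$ is locally trivial in the Zariski
topology. In particular $X_0(\Q)=\Gamma(\Q)\backslash Y(\Q)$. We also see
that $X$ is birational to the projective space~\eqref{eq:Gale}.

Let $E_j$ be the closure in $X$ of the divisor $t_j=\infty$. Let
$L\in\Pic X=\Pic X_0$ be the line bundle associated with the character $a$
of $\Gamma$. Thus its points over $X_0$ are the classes
$[t,c]=[\gamma t,ac]$.

\begin{lemma}\label{lem:Pic}
The classes $L,E_1,\ldots,E_m$ form a basis of $\Pic X$, and also of
$\Pic X_{\overline\Q}$. We have $T_j=L+2E_j$ and
\[
-K_X=\sum_{j=1}^mT_j-2L=(m-2)L+2\sum_{j=1}^mE_j .
\]
\end{lemma}

\begin{proof}
Line bundles on $X_0$ are $\Gamma$-linearised line bundles on $Y$. The
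invariant divisors $t_j=\infty$ form a basis of $\Pic Y$. Since $Y$ has only
constant units, the linearisations of the trivial bundle are the characters
of $\Gamma$, that is, the powers of $a$. This proves the first claim.

Next, $\pi^*T_j$ is the tangent bundle of the $j$th factor. The map
$[t,c]\mapsto c\,\partial/\partial t_j$ from $L$ to $T_j$ vanishes to order
two along $E_j$ and nowhere else. Finally, $\pi^*T_X$ is the quotient of
$T_Y$ by $\Lie\Gamma$, on which $\Gamma$ acts with determinant $a^2$.
\end{proof}

We use the coordinates $\beta_0=\langle\beta,L\rangle$ and
$\beta_j=\langle\beta,E_j\rangle$ on $(\Pic X)^\vee_\R$. In these,
\begin{equation}\label{eq:kappa}
\kappa(\beta)=(m-2)\beta_0+2\sum_{j=1}^m\beta_j,\qquad
\langle\beta,T_j\rangle=\beta_0+2\beta_j .
\end{equation}

\subsection{Elementary transformations}
Let $\#J$ be even. For $j\notin J$ we keep the line $\ell_j$ in
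$N^J_{\lambda_j}=N_{\lambda_j}$. For $j\in J$ we take the kernel of
$N^J_{\lambda_j}\to N_{\lambda_j}$. This makes $N^J\otimes\cO(\#J/2)$ a
parabolic bundle. The construction works in families, and performing it
twice at $\lambda_j$ only twists the bundle by $\cO(-\lambda_j)$. So it
defines an involution of $\sP$; see also~\cite{AFKM}. Composing
$X\to\sP$ with this involution gives a second structure of a full moduli
space on the {\it same\/} variety $X$. We call it the $J$-structure.

\begin{lemma}\label{lem:elem}
Each $D_I$ is a prime divisor, $D_{\{j\}}=E_j$, and $X^\circ\subseteq X_0$.
Passing to the $J$-structure preserves $X^\circ$ and replaces $E_j$ and
$T_j$ by $E_j^J$ and $T_j^J$.
\end{lemma}

\begin{proof}
The set $D_{\{j\}}$ is the locus where $N^{\{j\}}(-1)$, which has Euler
characteristic zero, has a non-zero section. So it is locally the zero set
of one determinant. On $X_0$ the condition is that $\ell_j$ be the fibre of
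$\cO(1)$. As $X_0$ is big, we get $D_{\{j\}}=E_j$. Outside $X_0$ the bundle
$N$ contains $\cO(2)$, and so $N^{\{j\}}$ contains $\cO(1)$. Hence
$X\setminus X_0\subseteq D_{\{j\}}$.

Up to a twist we have $(N^J)^I\cong N^{J\triangle I}$. So passing to the
$J$-structure replaces $D_I$ by $D_{J\triangle I}$. In particular, every
$D_I$ is the divisor $E_1$ of some structure. Finally, for $j\in J$ the new
line is isomorphic to $N_{\lambda_j}/\ell_j$ and the new quotient is
isomorphic to $\ell_j$. So $T_j$ is replaced by its dual.
\end{proof}

\subsection{Pencils of matrices}\label{sec:pencil}
A point of $X_0(\Q)$ may be close to $X\setminus X_0$ at many places. To
control this we need a presentation of $\cN$ which is valid on all of $X$.

Choose $k$ such that $\cN(k-1)$ is globally generated on every fibre of
$X\times\P^1\to X$. The direct images $\cA_0$ and $\cA_1$ of $\cN(k-1)$ and
$\cN(k)$ are vector bundles on $X$ of ranks $2k+1$ and $2k+3$. We have the
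standard functorial resolution
\[
0\to\cA_0\boxtimes\cO(-1)\to\cA_1\boxtimes\cO\to\cN(k)\to0 .
\]
In frames of $\cA_0$ and $\cA_1$, the first map is a pencil $A+\lambda A'$
of $(2k+3)\times(2k+1)$ matrices. Let $V$ be the vector space of all such
pencils. It is acted on by
\[
G=(\GL_{2k+1}\times\GL_{2k+3})/\Gm ,
\]
and we write $\chi(g)$ for the determinant of $g$ on $V$. The pairs of
frames, up to a common scalar, form a Zariski locally trivial $G$-torsor
$\cF\to X$ with an equivariant map $\varpi:\cF\to V$.

Fix a pencil $x_0\in V(\Q)$ arising from $N_0$, and let $V_0$ be its orbit.
By functoriality, the stabiliser of $x_0$ is $\Gamma$, the fibre
$\varpi^{-1}(x_0)$ is $Y$, and $\varpi^{-1}(V_0)$ is the part of $\cF$ above
$X_0$.

\begin{lemma}\label{lem:orbit}
The orbit $V_0$ is a big open subset of $V$, and $\chi=a^{-2}$ on $\Gamma$.
\end{lemma}

\begin{proof}
The orbit is open because
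\[
\dim G-\dim\Gamma=(2k+1)^2+(2k+3)^2-4=2(2k+1)(2k+3).
\]
Hence $V\cong\Lie G/\Lie\Gamma$ as a $\Gamma$-module, which gives the value
of $\chi$. A divisor in $V\setminus V_0$ would be defined by a non-constant
semi-invariant, whose character is trivial on $\Gamma$. The character group
of $G$ has rank one and $\chi$ has infinite order on $\Gamma$, so this
character is trivial. The semi-invariant is then constant on $V_0$, which is
impossible.
\end{proof}

Let $dx$ be the restriction to $V_0(\A)$ of the Haar measure of $V(\A)$. It
is non-zero by Lemma~\ref{lem:orbit}. Since $G\to V_0$ is Zariski locally
trivial, every $x\in V_0(\A)$ can be written as $g_xx_0$ with
$g_x\in G(\A)$. We write the elements of $\Gamma$ as $au$, where $a$ is a
dilation and $u=(\xi,\eta)$ is a translation. Then $d^\times a\,du$ is a
left Haar measure on $\Gamma(\A)$, and $|a|^2\,d^\times a\,du$ is a right
Haar measure.

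\begin{lemma}\label{lem:Haar}
The Haar measure on $G(\A)$ can be normalised so that for every measurable
$f\ge0$ on $G(\A)/\Gamma(\Q)$,
\[
\int f(g)\,dg=\int_{V_0(\A)}\int_{\A^\times/\Q^\times}
|\chi(g_xa)|^{-1}\int_{(\A/\Q)^2}f(g_xau)\,du\,d^\times a\,dx .
\]
\end{lemma}

\begin{proof}
For functions on $G(\A)$, consider the same expression with $a\in\A^\times$
and $u\in\A^2$. It does not depend on the choice of $g_x$, and it is left
invariant because $d(gx)=|\chi(g)|\,dx$. So it is a Haar measure. It remains
to divide by $\Gamma(\Q)$.
\end{proof}

We now express heights in terms of the pencil. The fibre at $\lambda_j$ of
the bundle defined by $A+\lambda A'$ is the cokernel of $A+\lambda_jA'$.
Over $\Q_v$ we give it the quotient of the standard norm on $\Q_v^{2k+3}$,
which is the maximum norm or the Euclidean norm. This induces an adelic
metric on the pull-back of $T_j$ to $\cF$.

An element $g\in G(\A)$ identifies the cokernels for $x_0$ and $gx_0$, up to
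a scalar. So it gives, up to scalars, a norm on each
$(N_0)_{\lambda_j}\otimes\Q_v=\Q_v^2$, which is standard for almost all $v$.
For $y\in\A$, let $H_{j,g}(y)^{-1}$ be the product over $v$ of the induced
norms of the tangent vector $\partial/\partial t_j$ at $y_v$. By the Iwasawa
decomposition, there are $a_j\in\A^\times$ and $\xi_j\in\A$, depending only
on $g$, such that
\begin{equation}\label{eq:Iwasawa}
H_{j,g}(y)=|a_j|^{-1}\|a_j(y+\xi_j)\|^2 .
\end{equation}
By construction, for a translation $u=(\xi,\eta)$ we have
\begin{equation}\label{eq:transl}
H_{j,gu}(y)=H_{j,g}(y+\xi+\lambda_j\eta).
\end{equation}

\begin{lemma}\label{lem:heights}
Let $\Omega\subset\cF(\A)$ be compact. Suppose that $y\in Y(\Q)\cap\Q^m$ and
$g\in G(\A)$ satisfy $gy\in\Omega$, and let $P=\pi(y)$. Then
\[
\exp\langle\vh(P),T_j\rangle\asymp H_{j,g}(y_j),\qquad
\exp\langle\vh(P),-2L\rangle\asymp|\chi(g)|^{-1}.
\]
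\end{lemma}

\begin{proof}
For the first estimate, we compute the height using the rational vector
$\partial/\partial t_j$ at $y$. On $\Omega$, the metric pulled back from $X$
and the metric defined by the pencil have a bounded ratio.

For the second, by Lemma~\ref{lem:orbit} the line bundle on $X$ associated
with $\cF$ and $\chi$ agrees with $-2L$ on $X_0$, and hence on $X$. Its
rational vector $[y,1]$ equals $\chi(g)[gy,1]$. The product of the norms of
$[gy,1]$ is $\asymp1$ for $gy\in\Omega$.
\end{proof}

\section{Proof of Theorem~\ref{thm:multi}}

\subsection{Reduction to one structure}\label{sec:reduce}
For every $\beta$ there is a set $J$ of even size with
$\langle\beta,T_j^J\rangle\ge0$ for $j=2,\ldots,m$. Indeed, we take those
$j\ge2$ for which $\langle\beta,T_j\rangle<0$, and add the index $1$ if the
parity requires it. The objects $X^\circ$, $\vh$, $\kappa$ and $\tau$ do not
depend on the structure. So by Lemma~\ref{lem:elem} we may assume, in both
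parts of the theorem, that $J=\emptyset$. In particular,
\begin{equation}\label{eq:Rj}
R_j=e^{\beta_0+2\beta_j}\quad\text{satisfies}\quad R_j\ge1
\qquad\text{for }j=2,\ldots,m.
\end{equation}
It is convenient to work at first with the larger set
\[
X^*=X_0\setminus(E_1\cup\cdots\cup E_m)\supseteq X^\circ,
\]
whose rational points are the $\Gamma(\Q)$-orbits in $Y(\Q)\cap\Q^m$.

\subsection{Upper bound}
The following lemma proves part~(i). It also shows that no mass escapes from
$X_0(\A)$.

\begin{lemma}\label{lem:tight}
Uniformly over $\beta$ satisfying~\eqref{eq:Rj}, there are
$O(e^{\kappa(\beta)})$ points $P\in X^*(\Q)$ with $\vh(P)\in\beta+\cB$.
Moreover, for every $\delta>0$ there is a compact subset of $X_0(\A)$,
independent of $\beta$, which contains all but $O(\delta e^{\kappa(\beta)})$
of them.
\end{lemma}

\begin{proof}
The map $\cF(\A)\to X(\A)$ is open and surjective, and $X(\A)$ is compact.
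So some compact set in $\cF(\A)$ maps onto $X(\A)$. Let $\Omega$ be its
product with a compact neighbourhood of the identity in $G(\A)$. Then
\begin{equation}\label{eq:thick}
\vol\{g\in G(\A):~gy\in\Omega\}\gg1\qquad\text{for all }y\in Y(\Q).
\end{equation}
The set $\cK=\varpi(\Omega)\cap V_0(\A)$ has finite measure, since
$\varpi(\Omega)$ is compact in $V(\A)$.

Let $P=\pi(y)$ be one of the points to be counted, and let $gy\in\Omega$. By
Lemma~\ref{lem:heights}, for some constant $C$ we have
\[
gx_0\in\cK,\qquad |\chi(g)|^{-1}\asymp e^{-2\beta_0},\qquad
H_{j,g}(y_j)\le CR_j\quad(1\le j\le m).
\]
Let $\iota(g)$ be the indicator function of the first two conditions, and
let $n_j(g)$ be the number of $y_j\in\Q$ satisfying the third. We
sum~\eqref{eq:thick} over $P$ and unfold, recalling that $\Gamma(\Q)$ acts
freely on $Y(\Q)$. This shows that the number of points is
\[
\ll\int_{G(\A)/\Gamma(\Q)}\iota(g)\,n_1(g)\cdots n_m(g)\,dg .
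\]

By~\eqref{eq:Iwasawa}, \eqref{eq:Rj} and Lemma~\ref{lem:adelic}, we have
$n_j(g)\ll R_j$ for $j\ge2$ and for every $g$. By~\eqref{eq:transl} and
Lemma~\ref{lem:adelic}, we also have
\[
\int_{(\A/\Q)^2}n_1(gu)\,du\ll R_1,
\]
however small $R_1$ may be. We now apply Lemma~\ref{lem:Haar}. The function
$\iota$ is invariant under $u$. For each $x$ it confines $\log|a|$ to an
interval of bounded length, since $\chi(g_xa)=\chi(g_x)a^{-2}$. So the
number of points is
\begin{equation}\label{eq:upper}
\ll\vol(\cK)\,e^{-2\beta_0}R_1\cdots R_m=\vol(\cK)\,e^{\kappa(\beta)} .
\end{equation}

For the second claim, choose a compact set $\cK'\subset V_0(\A)$ with
$\vol(\cK\setminus\cK')\le\delta$. The set $\Omega\cap\varpi^{-1}(\cK')$ is
compact in the adelic space of $\cF\times_VV_0$. So its image in $X_0(\A)$
is compact. If $P=\pi(y)$ lies outside this image, then $gy\in\Omega$
implies $gx_0\in\cK\setminus\cK'$. For such points we therefore
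obtain~\eqref{eq:upper} with $\cK\setminus\cK'$ in place of $\cK$.
\end{proof}

\subsection{Main term}
We use the coordinates of Section~\ref{sec:generic} to identify
$(\Pic X)^\vee_\R$ with $\R^{m+1}$.

\begin{lemma}\label{lem:main}
Let $\varphi\in C_c(X_0(\A))$ and $W\in C_c(\R^{m+1})$. If $\beta\to\infty$
as in Theorem~\ref{thm:multi}{\rm(ii)}, with $J=\emptyset$, then
\[
e^{-\kappa(\beta)}\sum_{P\in X^*(\Q)}\varphi(P)W(\vh(P)-\beta)
\longrightarrow\int\varphi\,d\tau\int W(s)e^{\kappa(s)}\,ds .
\]
\end{lemma}

\begin{proof}
We first describe the heights and the measure $\tau$ on $Y$. The bundle
$\pi^*L$ has the nowhere vanishing section $\sigma_0(t)=[t,1]$. Let
$\sigma_j$ be the canonical section of $\pi^*\cO(E_j)$. For $t\in Y(\Q_v)$,
we write the norms of these sections in the metrics pulled back from $X$ as
\[
|\sigma_0(t)|_v=e^{-c_{0,v}(t)},\qquad
|\sigma_j(t)|_v=e^{-c_{j,v}(t)}\|t_j\|_v^{-1}.
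\]
Each $e^{-c_{j,v}}$ is the ratio of two adelic metrics. So
$c=\sum_v(c_{0,v},\ldots,c_{m,v})$ is a continuous map from $Y(\A)$ to
$\R^{m+1}$.

Let $y\in Y(\Q)\cap\Q^m$ and $\gamma=au\in\Gamma(\A)$, and put $t=\gamma y$.
Since $[y,1]=a[t,1]$, we have
\begin{equation}\label{eq:h}
\vh(\pi(y))=(-\log|a|,\log\|t_1\|,\ldots,\log\|t_m\|)+c(t).
\end{equation}

Let $d\gamma=|a|^2\,d^\times a\,du$ be the right Haar measure. Since
$Y(\A)\to X_0(\A)$ is a principal $\Gamma(\A)$-bundle, there is
$\Phi\in C_c(Y(\A))$ with
\[
\int_{\Gamma(\A)}\Phi(\gamma t)\,d\gamma=\varphi(\pi(t)).
\]
We claim that
\begin{equation}\label{eq:Tam}
\int_{Y(\A)}\Phi(t)e^{-\kappa(c(t))}\,d\mu(t)=\int\varphi\,d\tau .
\end{equation}
Indeed, by Lemma~\ref{lem:Pic} there is an isomorphism from $\pi^*(-K_X)$ to
$-K_Y$ taking $\sigma_0^{m-2}\sigma_1^2\cdots\sigma_m^2$ to
$\partial/\partial t_1\wedge\cdots\wedge\partial/\partial t_m$. The measure
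on $Y(\A)$ defined by the transported metric is $e^{-\kappa(c)}d\mu$. The
right invariant form $a\,da\wedge d\xi\wedge d\eta$ on $\Gamma$ gives a
second such isomorphism. For its measure, \eqref{eq:Tam} is Fubini's
theorem: the convergence factors $(1-1/p)^{m+1}$ for $X$ and $(1-1/p)^{-1}$
for $\Gamma$ multiply to those of $\mu$. As $Y$ has only constant units, the
two isomorphisms differ by an element of $\Q^\times$. By the product formula
they give the same measure, which proves~\eqref{eq:Tam}.

After unfolding, the sum in the lemma becomes
\[
\int_{\Gamma(\A)/\Gamma(\Q)}\ \sum_{y\in Y(\Q)\cap\Q^m}
\Phi(\gamma y)\,W(\vh(\pi(y))-\beta)\,d\gamma .
\]
A fundamental domain consists of the $\gamma$ whose real component is
$(1/\eps,\xi,\eta)$ with $\eps>0$ and $\xi,\eta\in[0,1)$, and whose finite
part $\gamma_{\mathrm f}$ lies in $\Gamma(\widehat\Z)$. For such $\gamma$ we
have $\gamma y=\gamma_{\mathrm f}t$, with $t$ as in~\eqref{eq:tj}. The group
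$\Gamma(\widehat\Z)$ has volume $1$ and preserves $\mu$ and each $\|t_j\|$.

We put $\eps=e^{\beta_0+s_0}$ and $Q_j=e^{\beta_j}$, and for
$s=(s_0,\ldots,s_m)$ we define
\[
\Psi_{s_0}(t,s_1,\ldots,s_m)=\int_{\Gamma(\widehat\Z)}
\Phi(\gamma_{\mathrm f}t)\,W(s+c(\gamma_{\mathrm f}t))\,d\gamma_{\mathrm f}.
\]
This is a continuous function of $(t,s)\in Y(\A)\times\R^{m+1}$ with compact
support. We have
\[
\eps^{-2}\prod_{j=1}^m(\eps Q_j^2)=e^{\kappa(\beta)+(m-2)s_0}.
\]
So by~\eqref{eq:h}, the left hand side in the lemma is equal to
\[
\int_\R e^{(m-2)s_0}\,\Sigma(\Psi_{s_0})\,ds_0 .
\]

For bounded $s_0$, our assumption on $\beta$ gives $\log\Delta\gg|\beta|$
for large $\beta$, while $\log\Theta\ll|\beta|$. Thus Lemma~\ref{lem:joint}
applies. By dominated convergence, the last integral tends to
\[
\iint\Phi(t)\,W(s+c(t))\,e^{\kappa(s)}\,d\mu(t)\,ds .
\]
Shifting $s$ by $c(t)$ and using~\eqref{eq:Tam}, we obtain the result.
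\end{proof}

\subsection{Concluding the proof}
Fix $W\ge0$ and consider the measures
\[
e^{-\kappa(\beta)}\sum_{P\in X^*(\Q)}W(\vh(P)-\beta)\,\delta_P
\]
on $X_0(\A)$. They converge vaguely by Lemma~\ref{lem:main}, and they are
tight by Lemma~\ref{lem:tight}. So Lemma~\ref{lem:main} holds for all
bounded continuous $\varphi$ on $X_0(\A)$. In particular it holds for the
restrictions of continuous functions on $X(\A)$, and $X_0(\A)$ has full
measure in $X(\A)$.

The adelic points whose real component lies outside $X^\circ$ form a closed
set of measure zero. So we may replace $X^*$ by $X^\circ$. Finally, taking
$\varphi\ge0$ and approximating the indicator function of $\cB$ from above
and below by continuous functions, we obtain part~(ii).

\section{Proof of Theorem~\ref{thm:moduli}}\label{sec:sum}

\subsection{The dual of the effective cone}
The value of $\rho$ is given by Lemma~\ref{lem:Pic}. The cones $\cC_J$ have
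disjoint interiors, because $J$ is determined by $J\cap\{2,\ldots,m\}$. We
claim that
\begin{equation}\label{eq:tile}
\Eff(X)^\vee=\bigcup_{\#J\ \mathrm{even}}\cC_J .
\end{equation}
This can be deduced from~\cite{CT}, but it also follows at once from what we
have proved. If $\beta\in\Eff(X)^\vee$, then $\beta\in\cC_J$ for the set $J$
chosen in Section~\ref{sec:reduce}. Conversely, let $\beta$ be interior to
$\cC_J$ and let $D$ be an effective divisor. By
Theorem~\ref{thm:multi}(ii), for all large $r$ there are rational points $P$
outside $D$ with $\vh(P)=r\beta+O(1)$. The function
$\langle\vh(P),D\rangle$ is bounded below outside $D$, so
$\langle\beta,D\rangle\ge0$. This proves~\eqref{eq:tile}.

In the coordinates given by the $J$-structure, $\cC_J$ is the union of two
simplicial cones. The first is defined by $\beta_0,\ldots,\beta_m\ge0$. The
second is defined by
\[
\beta_0\le0,\qquad\beta_1\ge0,\qquad\beta_0+2\beta_j\ge0\quad(2\le j\le m),
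\]
and on it we rewrite~\eqref{eq:kappa} as
\[
\kappa(\beta)=-\beta_0+2\beta_1+\sum_{j=2}^m(\beta_0+2\beta_j).
\]
We see that $\kappa(\beta)\gg|\beta|$ on $\cC_J$. The integrals of
$e^{-\kappa}$ over the two cones are $2^{-m}/(m-2)$ and $2^{-m}$. Hence
\[
\alpha(X)=\frac{2^{m-1}}{m!}\cdot2^{-m}\left(\frac1{m-2}+1\right)
=\frac{m-1}{2(m-2)\,m!}.
\]

\subsection{Summation over the heights}
For $P\in X^\circ(\Q)$, all the numbers $\langle\vh(P),D_I\rangle$ are
bounded below. Choosing $J$ for $\vh(P)$ as in Section~\ref{sec:reduce}, we
see that $\vh(P)$ lies within a bounded distance of $\cC_J$.

We tile the half-space $\kappa\le\log B$ by translates of a fixed half-open
parallelepiped, arranged in the layers
\[
\log B-i-1<\kappa\le\log B-i,\qquad i=0,1,\ldots.
\]
Each layer has $O((\log B)^m)$ tiles within a bounded distance of the
cone~\eqref{eq:tile}. By Theorem~\ref{thm:multi}(i), each tile of the $i$th
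layer accounts for $O(Be^{-i})$ points.

Fix $\delta>0$. In each layer, $O(\delta(\log B)^m)$ of these tiles come
within distance $\delta\log B$ of the boundary of some $\cC_J$. Altogether
they contribute $O(\delta B(\log B)^m)$. The remaining tiles lie in fixed
closed cones of the kind allowed in Theorem~\ref{thm:multi}(ii), at distance
at least $\delta\log B$ from the origin. So that result applies to them
uniformly. Letting $\delta\to0$, we find that the sum in
Theorem~\ref{thm:moduli} is
\[
\int\varphi\,d\tau
\int_{\substack{\beta\in\Eff(X)^\vee\\ \kappa(\beta)\le\log B}}
e^{\kappa(\beta)}\,d\beta+o\bigl(B(\log B)^m\bigr).
\]
By homogeneity, the last integral is
\[
\alpha(X)\int_0^{\log B}e^uu^m\,du=(\alpha(X)+o(1))B(\log B)^m ,
\]
and the theorem follows.

\section{Proofs of Theorem~\ref{thm:blowup} and Corollary~\ref{cor:Fano}}
\label{sec:examples}

\subsection{The blow-up}
Let $Y\subset(\P^1)^m$ be the set of $t$ such that
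\begin{itemize}
\item at most one coordinate $t_j$ is infinite;
\item there are no $\xi,\eta$ with $t_j=\xi+\lambda_j\eta$ for $m-1$ values
of $j$.
\end{itemize}
This set is $\Gamma$-invariant. It is open, because at most one of the
numbers $\xi+\lambda_j\eta$ can stay bounded as $(\xi,\eta)\to\infty$. It is
big, because $m-3\ge2$.

The part of $Y$ where all coordinates are finite is a $\Gamma$-torsor over
the complement of $p_1,\ldots,p_m$ in the space~\eqref{eq:Gale}. Now allow
$t_i=\infty$ for one fixed $i$. Forgetting $t_i$ is the projection
$\P^n\setminus\{p_i\}\to\P^{n-1}$. Its fibres are affine lines with
coordinate $t_i$. Adding the section $t_i=\infty$ completes it to the
$\P^1$-bundle which is the blow-up of $\P^n$ in $p_i$. These charts glue to
show that $Y$ is a $\Gamma$-torsor over the blow-up $X$ in all $m$ points.
So $X$ is a full moduli space, and the $E_j$ are its exceptional divisors.

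It remains to identify the set~\eqref{eq:Xcirc}. Let $\#I=2k+1\ge3$ and let
all the $t_j$ be finite. The point lies on $D_I$ exactly when there is a
non-zero map $\cO(1-k)\to N_0^I$. Such a map is a non-zero pair of
polynomials $(u_0,u_1)$ with
\[
\deg u_0\le k-1,\qquad\deg u_1\le k,\qquad
u_1(\lambda_j)=t_ju_0(\lambda_j)\quad(j\in I).
\]
It exists exactly when $f_I(t)=0$. Also, $f_I$ vanishes at $p_j$ when
$j\notin I$. So the two definitions of $X^\circ$ agree, and
Theorem~\ref{thm:blowup} is the case $\varphi=1$ of
Theorem~\ref{thm:moduli}.

\subsection{Spaces of stable bundles}
The proof of Lemma~\ref{lem:Pic} shows that $\Pic\sP\cong\Z^{m+1}$ and that
$\sP$ has only constant units. So every prime divisor of $\sP$ has a
non-zero class, and removing it lowers the Picard rank. Hence a non-empty
$X_w$ is full exactly when its Picard rank is $m+1$.

For Corollary~\ref{cor:Fano} we check directly that the unstable locus in
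$(\P^1)^m$ has codimension at least $2$. Let $m$ be odd and let all the
$w_j$ be $1/2$. A subbundle $F\subset N_0$ of degree $d$, containing $s$ of
the lines, violates~\eqref{eq:stable} exactly when
\[
s>m/2+1-2d .
\]
For $d\le1$ the subbundles of degree $d$ form a family of dimension $2-2d$,
and there are none with $d>1$. So the corresponding locus has codimension at
least $s-(2-2d)>m/2-1>1$. Thus $X_w$ is full and Theorem~\ref{thm:moduli}
applies.

\section{Comments and open questions}

Our proof gives no explicit error term, because Lemma~\ref{lem:tight} is
qualitative and the boundaries of the cones $\cC_J$ are treated only by an
upper bound. An expansion with lower order terms should require the joint
distribution of the $m$ lattices in the range where several of the $R_j$ are
bounded.

We have assumed that the ground field is $\Q$ and that all the marked points
are rational. It would be interesting to treat Galois stable sets of $n+3$
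points over a number field. One then has fewer rational elementary
transformations, and the averaging over the first line needs a substitute.

Beyond $n+3$ general points, the blow-up is log Fano only for at most eight
points of $\P^2$, seven points of $\P^3$ and eight points of $\P^4$,
see~\cite{AM}. Our method does not reach these cases. For example, on a
cubic surface the analogues of all the classes $T_j$ have degree $-1$ on an
anticanonical curve, and no Cremona transformation changes this.

Finally, one may ask the same questions for parabolic bundles of higher
rank. Here the first obstacle is that Lemma~\ref{lem:prim} has no uniform
analogue for lattices of rank three or more.

\end{document}
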